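\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Pro{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\vt{\vartheta}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Metastability and phase coexistence for stochastic reaction-diffusion equations in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, to first order in the noise strength $\e$, the phase diagram of a bistable reaction-diffusion equation on $\R^d$, $d\ge2$, with an external field $\e h$ and spatially colored, additive or multiplicative noise. No Gibbs measure is available. We give explicit numbers $h_-\le h_+$ such that the equation has at least two invariant measures when $h_-<h<h_+$, and a unique, globally attracting one when $h\notin[h_-,h_+]$. Under an explicit asymmetry condition, which the Allen--Cahn equation with suitable multiplicative noise satisfies, $h_-<h_+$ for a generic noise covariance. Two phases then coexist on a whole interval of fields, which cannot happen for a ferromagnet in equilibrium. On a torus, both states have lifetimes at least exponential in the side length inside this interval. Outside it, one of the two lifetimes stays bounded.
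\end{abstract}

\section{Introduction}

This paper concerns the bistable stochastic reaction-diffusion equation
\begin{equation}\label{spde}
du=\big(\Delta u+f(u)+\e h\big)\,dt+\sqrt\e\,g(u)\,dW(t,x),\qquad x\in\R^d,\quad d\ge2 .
\end{equation}
The nonlinearity $f$ has two stable zeros $\pm1$ of equal depth, the model case being $f(u)=u-u^3$. The number $h$ is an external field and the function $g$ is strictly positive. The noise $W$ is white in time and smooth in space, and the integral is It\^o's.

Salins and Spiliopoulos \cite{SS} extended the exit theory of \cite{FW,FJ} to reaction-diffusion systems on a bounded interval, allowing multiplicative noise and non-gradient drift. They showed that the time needed to leave the domain of attraction of a stable state grows like $\exp(V/\e)$, where $V$ is a quasipotential. For gradient systems the prefactor is also known \cite{Barret,BG,BD}. All these results fix the domain and let $\e\to0$. They leave open whether a metastable state is a true phase, that is, whether its lifetime diverges with the size of the domain when the noise is held fixed.

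For reversible dynamics this is a question of equilibrium statistical mechanics. A ferromagnet has several phases for at most countably many values of the field \cite{LM}, and coexistence in the $\phi^4_2$ model is proved through its Gibbs measure \cite{GJS}. In dimension $d\ge2$, however, function-valued solutions require colored noise, as noted in \cite{SS}. With colored noise the Gibbs description is lost, even when $g$ is constant.

Our purpose is to answer the question for \eqref{spde}. We define an explicit function $H$ on the unit sphere, with minimum $h_-$ and maximum $h_+$, and prove the following for small $\e$.
\begin{itemize}
\item If $h_-<h<h_+$, there are two invariant measures, concentrated near $+1$ and near $-1$. On a torus of side $L$ both states survive for a time exponential in $L$.
\item If $h\notin[h_-,h_+]$, there is only one invariant measure and it attracts every solution. The lifetime of the other state is bounded as $L\to\infty$.
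\item Under an explicit asymmetry condition on $f$ and $g$, $h_-<h_+$ for a generic covariance of $W$.
\end{itemize}
Thus weak colored noise generically widens the transition point of the deterministic equation into an interval.

The mechanism is as follows. The deterministic equation is an isotropic gradient flow, and for $h=0$ its planar fronts are at rest. Noise makes a front with normal $e$ drift at a speed proportional to $\e(h-H(e))$. When $h_-<h<h_+$, each phase advances in some pair of opposite directions. A droplet of either phase is therefore squeezed by the other in a time proportional to its diameter.

That linear erosion of droplets protects a phase from noise is Toom's discovery for cellular automata \cite{Toom}; see also \cite{BS,BrG,SST}. Bennett and Grinstein \cite{BeG} observed that it lets irreversible systems violate the Gibbs phase rule. For Langevin equations with anisotropic gradient terms this was argued heuristically and numerically in \cite{HJG}. Related squeezing mechanisms in lattice models appear in \cite{LGE,LR}. Noise-induced drift of a single front was studied in \cite{BB,HH} in one dimension and in \cite{vdBH} for planar waves. In one dimension, large systems have been treated through the Gibbs measure \cite{OWW}, and ergodicity on the line is studied in \cite{SZZ}. We know of no earlier proof of a phase transition for a reaction-diffusion equation with nowhere vanishing noise and without a reversible structure.

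The new analytic difficulty is that the drift, of order $\e$, is much smaller than the fluctuations of the front, of order $\sqrt\e$. We have to follow an unbounded rough front until the drift dominates, and to do so with a statement that is local, holds for all initial data, and can be iterated (Proposition \ref{front}).

Our results do not cover the endpoints $h=h_\pm$. In particular, when $H$ is constant, as it is for radial covariances or for odd $f$ and even $g$, we prove uniqueness for all fields but one, and that one remains open.

Sections \ref{S2} and \ref{S3} contain the assumptions and the local estimates, and Section \ref{S4} states the main theorems. Section \ref{S5} computes the speed of a front. Sections \ref{S6}, \ref{S7} and \ref{S8} prove the three theorems in turn. The local estimates are proved in the appendix.

\section{Assumptions and notation}\label{S2}

\begin{assumption}
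The function $f$ is a polynomial of odd degree at least three with negative leading coefficient. It has exactly three real zeros, all simple, and the outer ones are $\pm1$. Moreover $f'(u)<0$ for $|u|\ge1$, and $\int_{-1}^1f=0$.
\end{assumption}

\begin{assumption}
The function $g$ is smooth and strictly positive, and $g'$ has compact support.
\end{assumption}

\begin{assumption}
$W(t)=q*\widetilde W(t)$, where $\widetilde W$ is a cylindrical Wiener process on $L^2(\R^d)$ and $q\in C_c^\infty(\R^d)$ is not identically zero.
\end{assumption}

These assumptions are in force throughout. The spatial covariance $Q$ of $W$ is smooth and compactly supported, and $\hat Q=|\hat q|^2$. An event is \emph{determined by the noise} in a space-time region if it is measurable with respect to the increments of $\widetilde W$ there. On a torus, $\widetilde W$ is periodic and solutions are viewed as periodic functions on $\R^d$.

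Let $m$ be the increasing solution of $m''+f(m)=0$ with $m(\pm\infty)=\pm1$ and $m(0)=0$. Its derivatives decay exponentially. We write $\la\cdot,\cdot\ra$ for integration in the variable $z\in\R$, and set
\[
S=\la m',m'\ra,\qquad \vt=f'(m),\qquad \gamma=g(m),\qquad A=\partial_z^2+\vt .
\]
Then $Am'=0$. Let $\Pi w=S^{-1}\la w,m'\ra m'$ and $w^\perp=w-\Pi w$. The linear stability of the front \cite{Sat,Henry} says that for some $\lambda>0$,
\begin{equation}\label{gap}
\|e^{tA}-\Pi\|_{L^\infty\to L^\infty}\le Ce^{-\lambda t}.
\end{equation}
Differentiating $Am'=0$ gives
\begin{equation}\label{ident}
Am''=-\vt'm',\qquad\text{and hence}\qquad \la\vt',m'^2\ra=0 .
\end{equation}

The symbol $\|\cdot\|$ is the supremum norm in space, and $B(x,\rho)$ is a Euclidean ball. We use the scales
\[
\delta=\e^{0.49},\qquad T=\e^{-0.7},\qquad \Lambda=\e^{-1}.
\]
An event has \emph{overwhelming probability} if, for every $K$, it fails with probability at most $\e^K$ for small $\e$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for every $\eta>0$ the inequality $|X|\le\e^{-\eta}Y$ holds with overwhelming probability. These statements, and the constants $c,C$, are uniform in positions, in directions and in bounded $h$.

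\section{The mild solution and its local properties}\label{S3}

The state space consists of the continuous functions with $e^{-|x|}u(x)\to0$ at infinity. We use the standard facts that \eqref{spde} has a unique mild solution for every initial condition and defines a Feller process; see \cite{BP,AM}. Since the noise is smooth in space, so is $u(t,\cdot)$ for $t>0$.

We first turn \eqref{spde} locally into a PDE. Given $x_0$, fix a smooth cutoff $\chi$ with $0\le\chi\le1$ and $|\nabla\chi|\le1$, equal to one on $B(x_0,6\Lambda)$ and supported in $B(x_0,7\Lambda)$. Set
\[
\zeta(t)=\sqrt\e\int_0^te^{(t-s)(\Delta-1)}\chi\,dW(s),\qquad \Gamma(u)=\int_0^u\frac{dv}{g(v)},\qquad U=\Gamma(u)-\zeta .
\]
By It\^o's formula, on $B(x_0,6\Lambda)$ the function $U$ is a classical solution of
\begin{equation}\label{pde}
\partial_tU=\Delta U+p(U+\zeta)|\nabla U+\nabla\zeta|^2+F(U+\zeta)+\e k(U+\zeta)+\zeta ,
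\end{equation}
where $p\circ\Gamma=g'$, $F\circ\Gamma=f/g$ and $k\circ\Gamma=h/g-Q(0)g'/2$. The function $p$ has compact support, $k$ is bounded, and $F(U)\,\mathrm{sign}\,U\le C-c|U|^3$.

Part (a) of the next lemma is a local bound of the kind proved in \cite{MW}.

\begin{lemma}\label{local}
Let $0\le t_0<T$.
\begin{enumerate}
\item[(a)] If $U$ solves \eqref{pde} on $(t_0,T]\times B(x_0,\rho)$, then on this set
\[
|U(t,x)|\le C\big(1+\sup|\zeta|+(t-t_0)^{-1/2}+(\rho-|x-x_0|)^{-1}\big).
\]
\item[(b)] Suppose $\sup_{t\le T}\|\zeta\|_{C^1}\le1$. On $[t_0,T]\times B(x_0,2\Lambda)$ let $U$ be a supersolution of \eqref{pde}, and let $\underline U$ be a subsolution with $|\underline U|+|\nabla\underline U|\le C_1$ and $\underline U(t_0)\le U(t_0)$. Then for small $\e$,
\[
U\ge\underline U-e^{-\Lambda/2}\qquad\text{on }[t_0,T]\times B(x_0,1).
\]
\end{enumerate}
Part (b) remains true if a nonnegative constant is added to the right side of \eqref{pde}.
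\end{lemma}

Part (a), used on the time interval $[t-1,t]$, bounds all moments of $\sup_{B(x,1)}|u(t)|$, uniformly in $t\ge1$, in $x$ and in the initial condition. The mild formula then gives local H\"older bounds, so the laws of $u(t)$, $t\ge2$, are tight.

In the next lemma $x=(z,y)\in\R\times\R^{d-1}$ are orthonormal coordinates.

\begin{lemma}\label{conv}
Let $G(t,x)$ be predictable and supported in $B(x_0,7\Lambda)$, and let $\e\le\theta\le C$. The following bounds hold for the supremum over $t\le T$.
\begin{enumerate}
\item[(a)] If $|G|\le\theta$ and $|\nabla G|\le C$, then $Y=\int_0^te^{(t-s)(\Delta-1)}G\,dW$ satisfies $\|Y\|_{C^1}\prec\theta$.
\item[(b)] If $\int|G|\,dz\le\theta$ and $\int|\nabla_yG|\,dz\le C$, then $I=\int_0^te^{(t-s)\Delta_y}\la G\,dW,1\ra$ satisfies $\|I\|\prec\theta T^{1/4}$ and $\|\nabla I\|\prec\theta$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{const}
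There is an event of overwhelming probability, determined by the noise in $[0,T]\times B(x_0,8\Lambda)$, on which every solution has the following properties on $B(x_0,1)$.
\begin{enumerate}
\item[(a)] $|u(T)|\le1+\delta/2$.
\item[(b)] If $u(0)\ge1-2\delta$ on $B(x_0,2\Lambda)$, then $u(t)\ge1-3\delta$ for $t\le T$, and $u(T)\ge1-\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the event $\sup_{t\le T}\|\zeta\|_{C^1}\le\e^{0.495}$. On it, bounded solutions of the ODE $\underline U'=F(\underline U)-C\e^{0.495}$ are subsolutions of \eqref{pde}.

For (a), start the ODE at time $1$ from the lower bound of Lemma \ref{local}(a). For (b), start it at time $0$ from $\Gamma(1-2\delta)$. In both cases $\underline U$ increases. At time $T$ it is within $O(\e^{0.495})$ of the stable zero $\Gamma(-1)$, respectively $\Gamma(1)$, of $F$. Now apply Lemma \ref{local}(b). The upper bound in (a) follows on replacing $u$ by $-u$.
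\end{proof}

\section{The phase diagram}\label{S4}

For $\xi\in\R$ and $\nu\ge0$ let
\[
\cK(\xi,\nu)=-\frac14\int_0^\infty e^{-2\nu t}\big\la\vt',\,|e^{tA}(\gamma e^{i\xi z})|^2\big\ra\,dt .
\]
By \eqref{gap} and \eqref{ident}, the pairing is $O(e^{-\lambda t})$ uniformly in $\xi$. Hence $\cK$ is bounded and continuous, and it is even in $\xi$. For a unit vector $e$ define
\begin{equation}\label{H}
H(e)=\frac1{(2\pi)^d}\int_{\R^d}\hat Q(k)\,\cK\big(k\cdot e,\ |k|^2-(k\cdot e)^2\big)\,dk .
\end{equation}
The function $H$ is continuous and even. Put $h_-=\min H$ and $h_+=\max H$.

We state the first two theorems for the state $+1$. Replacing $u$ by $-u$ changes $(h,H)$ into $(-h,-H)$, and gives the corresponding statements for $-1$.

\begin{theorem}[Stability]\label{T1}
Let $J\subset(h_-,\infty)$ be compact and let $K>0$. For all small $\e$ and all $h\in J$, the following hold.
\begin{enumerate}
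\item[(a)] The solution started from $u\equiv1$ satisfies
\begin{equation}\label{stay}
\Pro\big(u(t,x)<1-3\delta\big)\le\e^K
\end{equation}
for all $t\ge0$ and $x\in\R^d$.
\item[(b)] There is a translation invariant, invariant probability measure $\mu_+$ with $\mu_+(|u(x)-1|>3\delta)\le\e^K$.
\item[(c)] On a torus of side $L\ge\e^{-8}$, the solution started from $u\equiv1$ satisfies \eqref{stay} for all $t\le\exp(\e^8L)$.
\end{enumerate}
\end{theorem}

The corresponding statement for $-1$ holds when $h<h_+$. So there are two distinct invariant measures $\mu_+$ and $\mu_-$ when $h_-<h<h_+$.

\begin{theorem}[Uniqueness]\label{T2}
Let $J\subset(h_+,\infty)$ be compact and let $K>0$. For all small $\e$ and all $h\in J$, the following hold.
\begin{enumerate}
\item[(a)] There is $t_0=t_0(\e)$ such that \eqref{stay} holds for $t\ge t_0$, whatever the initial condition. It also holds at time $t_0$ on every sufficiently large torus.
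\item[(b)] Any two solutions driven by the same noise satisfy $u^1(t,x)-u^2(t,x)\to0$ in probability as $t\to\infty$. Consequently $\mu_+$ is the only invariant measure, and the law of every solution converges to it.
\end{enumerate}
\end{theorem}

The two theorems locate a sharp threshold for lifetimes. For $h<h_+$ the state $-1$ survives on a torus for a time exponential in $L$. For $h>h_+$ it is lost in a time that does not depend on $L$.

\begin{theorem}[The interval is generically nontrivial]\label{T3}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $\la\vt',\gamma\gamma''-\gamma'^2\ra\ne0$;
\item[(ii)] $g$ is constant and $\int(\vt')^3dz\ne0$.
\end{enumerate}
Then $h_-<h_+$ for all $q$ in a subset of $C_c^\infty(\R^d)$ that is open and dense for the $L^2$ norm.
\end{theorem}

\begin{remark}
Let $f(u)=u-u^3$, and let $g(u)=e^{\beta u}$ on $[-1,1]$. The quantity in (i) equals
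\[
6\beta\int_{-1}^1e^{2\beta u}u^2(1-u^2)\,du ,
\]
which is nonzero for every $\beta\ne0$. So the Allen--Cahn equation with this noise has two phases on an interval of fields, for generic $q$.

For an example with additive noise, let $f=-\Phi'$ with $\Phi=\frac14(1-u^2)^2(1+\beta u+\beta^2u^2)$. The quantity in (ii) equals $-2\int_{-1}^1(\Phi''')^3\Phi\,du=-\frac{768}{35}\beta+O(\beta^2)$, which is nonzero for small $\beta\neq0$.
\end{remark}

\section{The speed of a planar front}\label{S5}

Let $c_e=2(h-H(e))/S$. The next proposition says that, in time $T$, the phase $+1$ gains a distance of about $c_e\e T=c_e\e^{0.3}$ across a front with normal $e$.

\begin{proposition}\label{front}
Let $|e\cdot x_0-s|\le4\Lambda$. There is an event of overwhelming probability, determined by the noise in $[0,T]\times B(x_0,8\Lambda)$, on which the following holds for every solution. If
\[
u(0,x)\ge m(e\cdot x-s)-\delta\qquad\text{on }B(x_0,2\Lambda),
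\]
then
\[
u(T,x)\ge m\big(e\cdot x-s+c_e\e T-\e^{0.31}\big)-\delta\qquad\text{on }B(x_0,1).
\]
\end{proposition}

\begin{proof}
Use coordinates $z=e\cdot x-s$ and $y\in\R^{d-1}$, with $x_0=(z_0,0)$. Then $\chi=1$ on $B(0,2\Lambda)$. Let $\bar u$ solve \eqref{spde} with $\chi\,dW$ in place of $dW$ and with $\bar u(0)=m-\delta$. By Lemma \ref{local}(b), it suffices to show that with overwhelming probability $\|\bar u\|_{C^1}\le C$ on $[0,T]$ and
\begin{equation}\label{goal}
\bar u(T,z,y)\ge m(z+c_e\e T-\e^{0.31})-\delta/2\qquad\text{for }|y|\le1 .
\end{equation}

\emph{Step 1: notation.} Let $\cL=A+\Delta_y$ and $\varphi=\bar u-m$. Let $v$ be the Gaussian field that solves
\[
dv=\cL v\,dt+\chi\gamma\,dW,\qquad v(0)=0 .
\]
Define functions of $(t,y)$ by
\[
X=-\frac{\la\varphi,m'\ra}S,\quad b=\frac{\la\varphi,m''\ra}S,\qquad X_0=-\frac{\la v,m'\ra}S,\quad b_0=\frac{\la v,m''\ra}S .
\]
Thus $\varphi=-Xm'+\varphi^\perp$ and $v=-X_0m'+v^\perp$. Since $\la m',m''\ra=0$, the functions $b$ and $b_0$ depend only on $\varphi^\perp$ and $v^\perp$.

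Put $m_X=m(z-X)$ and $\psi=\bar u-m_X$, so that $\psi=\varphi^\perp+O(X^2)$. Let $\tau$ be the smaller of $T$ and the first time at which
\[
\|X\|\ge\e^{0.29}\qquad\text{or}\qquad\|\nabla X\|+\|\varphi^\perp\|_{C^1}\ge\e^{0.48}.
\]
Until Step 4, all estimates are uniform over $t\le\tau$, and stochastic integrands are multiplied by $1_{\{t\le\tau\}}$. On this time interval $\|\varphi\|\le C\e^{0.29}$, $\|\psi\|\le C\e^{0.48}$ and $\|\bar u\|_{C^1}\le C$.

\emph{Step 2: the stable part.} By \eqref{gap} and parabolic smoothing,
\[
\|e^{t\cL}w^\perp\|_{C^1}\le C(1+t^{-1/2})e^{-\lambda t}\|w\| .
\]
With $Y$ as in Lemma \ref{conv}(a),
\[
\int_0^te^{(t-s)\cL}G\,dW=Y(t)+\int_0^te^{(t-s)\cL}(1+\vt)Y(s)\,ds .
\]
So the $\perp$ part of this stochastic convolution is also $O_\prec(\theta)$ in $C^1$. In particular $\|v^\perp\|_{C^1}\prec1$.

The difference $\varphi-\sqrt\e v$ starts from $-\delta$ and solves a linear equation with operator $\cL$. Its forcing is $O(\varphi^2+\e)=O(\e^{0.58})$, and its noise coefficient is $\sqrt\e\,\chi\,(g(\bar u)-\gamma)=O(\e^{0.79})$. Therefore
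\begin{equation}\label{stable}
\|\varphi^\perp-\sqrt\e v^\perp\|_{C^1}+\|\psi-\sqrt\e v^\perp\|\prec\delta e^{-\lambda t}+\e^{0.58}.
\end{equation}

\emph{Step 3: a corrected position.} The drift of $X$ contains a term of size $|X|\,\|\psi\|$, which is larger than $\e$. We remove it by passing to
\[
\Theta=X(1+b).
\]
Let $n=(1+b)m'-Xm''$. It\^o's formula gives $d\Theta=(\Delta_y\Theta+\cD)\,dt+dM$, where
\begin{align*}
dM&=-\sqrt\e\,S^{-1}\la\chi g(\bar u)\,dW,n\ra,\\
\cD&=-S^{-1}\la\partial_z^2\bar u+f(\bar u)+\e h,\,n\ra-2\nabla X\cdot\nabla b+\tfrac d{dt}[X,b].
\end{align*}
Here $[X,b]$ is the covariation at a fixed $y$.

Let $A_X=\partial_z^2+f'(m_X)$. Since $m_X$ is a standing front,
\[
\partial_z^2\bar u+f(\bar u)=A_X\psi+\tfrac12f''(m)\psi^2+O\big(|X|\psi^2+|\psi|^3\big).
\]
We have $A_Xm_X'=0$, and $n=(1+b)m_X'+O(X^2+|bX|)$ in $W^{2,1}(dz)$. Hence
\[
\la A_X\psi,n\ra=\la\psi,A_Xn\ra=O(\e^{0.48+0.58}).
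\]
Using $\vt'=f''(m)m'$ and $\la1,m'\ra=2$, we obtain
\begin{equation}\label{drift}
\cD=-S^{-1}\big(\tfrac12\la\vt',\psi^2\ra+2\e h\big)-2\nabla X\cdot\nabla b+\tfrac d{dt}[X,b]+O(\e^{1.06}).
\end{equation}
In particular $|\cD|\le C\e^{0.96}$.

\emph{Step 4: closing the bootstrap.} The field $X_0$ solves
\[
dX_0=\Delta_yX_0\,dt-S^{-1}\la\chi\gamma\,dW,m'\ra ,
\]
so $\|\nabla X_0\|\prec1$ by Lemma \ref{conv}(b). Also $\Theta(0)$ is a constant of order $\delta$, and $\int|g(\bar u)n-\gamma m'|\,dz\le C\e^{0.29}$. Duhamel's formula, the bound $\|\nabla e^{t\Delta_y}w\|\le Ct^{-1/2}\|w\|$ and Lemma \ref{conv}(b) give
\[
\|\nabla\Theta-\sqrt\e\nabla X_0\|\prec\e^{0.96}\sqrt T+\e^{0.79}\prec\e^{0.61}.
\]
Since $\nabla X=(\nabla\Theta-X\nabla b)/(1+b)$, it follows that
\begin{equation}\label{grad}
\|\nabla X-\sqrt\e\nabla X_0\|\prec\e^{0.61}.
\end{equation}

Insert \eqref{stable} and \eqref{grad} into \eqref{drift}, and note that $\frac d{dt}[X,b]=\e\frac d{dt}[X_0,b_0]+O(\e^{1.29})$. The result is
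\[
\cD=\e\cD_0+O_\prec\big(\e^{1.06}+\delta^2e^{-\lambda t}\big),
\]
where
\[
\cD_0=-S^{-1}\big(\tfrac12\la\vt',(v^\perp)^2\ra+2h\big)-2\nabla X_0\cdot\nabla b_0+\tfrac d{dt}[X_0,b_0]
\]
satisfies $\|\cD_0\|\prec1$. By Lemma \ref{conv}(b), the martingale $M$ contributes $O_\prec(\sqrt\e\,T^{1/4})=O_\prec(\e^{0.325})$ to $\Theta$. Thus
\begin{equation}\label{theta}
\Theta(t)=\e\int_0^te^{(t-s)\Delta_y}\cD_0(s)\,ds+O_\prec(\e^{0.325}).
\end{equation}

We have now shown that $\|X\|\prec\e^{0.3}$, $\|\nabla X\|\prec\sqrt\e$ and $\|\varphi^\perp\|_{C^1}\prec\delta$. These bounds are strictly better than the thresholds that define $\tau$. Hence $\tau=T$ with overwhelming probability.

\emph{Step 5: averaging.} We evaluate the integral in \eqref{theta} at $t=T$, $y=0$. The kernel of $e^{t\cL}$ is at most $e^{Ct}$ times the heat kernel, $\Lambda^2/T\gg T$, and the test functions decay exponentially in $z$. So replacing $\chi$ by $1$ changes this integral by $O_\prec(1)$. After this replacement the fields are stationary in $y$, and $v^\perp$, $\nabla b_0$ and $\nabla X_0$ have bounded variances.

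For $t'\ge t$, the field $v^\perp(t')$ is the sum of $e^{(t'-t)\cL}v^\perp(t)$ and a term independent of the past. Each random term of $\cD_0(t')$ is a product of two Gaussian factors, at least one of which is linear in $v^\perp(t')$. By Wick's formula,
\[
|\mathrm{Cov}(\cD_0(t,y),\cD_0(t',y'))|\le Ce^{-\lambda|t-t'|}.
\]
The centered integral therefore has variance $O(T)$. It lies in the second Wiener chaos, where all $L^p$ norms are comparable \cite{Janson}. So it is $O_\prec(\sqrt T)$.

It remains to compute the mean. By It\^o's formula, stationarity in $y$ and \eqref{ident},
\[
\tfrac d{dt}\E[X_0b_0]=-2\,\E[\nabla X_0\cdot\nabla b_0]+\tfrac d{dt}[X_0,b_0]-S^{-1}\E\big[X_0\la\vt'm',v^\perp\ra\big].
\]
Again by \eqref{ident}, $\la\vt',v^2\ra=\la\vt',(v^\perp)^2\ra-2X_0\la\vt'm',v^\perp\ra$. Hence
\[
\E\,\cD_0(t)=-S^{-1}\big(\tfrac12\E\la\vt',v(t)^2\ra+2h\big)+\tfrac d{dt}\E[X_0b_0].
\]
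The quantity $\E[X_0b_0]$ is bounded. Indeed, it is the time integral of the pairing of a bounded kernel with an exponentially decaying one. Writing $\xi=k\cdot e$ and $\nu=|k|^2-\xi^2$, we also have
\[
\E\,v(t,z,y)^2=\frac1{(2\pi)^d}\int\hat Q(k)\int_0^te^{-2\nu s}\,|e^{sA}(\gamma e^{i\xi\cdot})(z)|^2\,ds\,dk .
\]
So $\E\la\vt',v(t)^2\ra=-4H(e)+O(e^{-\lambda t})$, and $\int_0^T\E\,\cD_0\,dt=-c_eT+O(1)$.

By \eqref{theta}, $\Theta(T,0)=-c_e\e T+O_\prec(\e^{0.325})$. By the bounds on $b$ and $\nabla X$, the same is true of $X(T,y)$ for $|y|\le1$. Finally, $\bar u=m_X+\psi$, and $\|\psi(T)\|\prec\sqrt\e$ by \eqref{stable}. This proves \eqref{goal}.
\end{proof}

We now iterate the proposition. Set
\[
w=\e^{-4},\qquad R=\e^{-7},\qquad N=\lceil\e^{-5}\rceil,\qquad T_*=NT .
\]
Fix a unit vector $e$ and orthonormal coordinates $x=(z,y)$ with $z=e\cdot x$. Consider two cases:
\begin{itemize}
\item the \emph{slab case}, where $r(x)=|z|$ and $h$ lies in a compact subset of $(H(e),\infty)$;
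\item the \emph{ball case}, where $r(x)=|x|$ and $h$ lies in a compact subset of $(h_+,\infty)$.
\end{itemize}
Write $\Omega(a,\rho)=\{x:r(x)\le a,\ |y|_\infty\le\rho\}$. In the ball case the condition on $y$ will be vacuous.

\begin{lemma}\label{growth}
In both cases there is an event of overwhelming probability, determined by the noise in $[0,T_*]\times\Omega(2w,2R)$, on which the following holds for every solution. If $u(0)\ge1-2\delta$ on $\Omega(w/2,3R/2)$, then
\[
u(T_*)\ge1-2\delta\ \text{ on }\Omega(3w/2,R/2),\qquad u\ge1-3\delta\ \text{ on }[0,T_*]\times\Omega(w/4,R/2).
\]
\end{lemma}

\begin{proof}
Choose $c>0$ with $c_{e'}\ge2c$ for the relevant directions $e'$. These are $\pm e$ in the slab case (recall that $H$ is even) and all directions in the ball case. Let
\[
a_1=w/2-3\Lambda,\qquad a_{n+1}=\min(a_n+c\e T,\ 3w/2+\Lambda).
\]
We claim that for $1\le n\le N$,
\begin{equation}\label{ind}
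u(nT,x)\ge m(a_n-r(x))-\delta\qquad\text{on }\Omega(3w/2+7\Lambda,\ 3R/2-3n\Lambda).
\end{equation}
Cover this region by unit balls $B(x_0,1)$. We use one application of Corollary \ref{const} or Proposition \ref{front} for each ball and each time step. The number of applications is polynomial in $1/\e$, so the events hold simultaneously with overwhelming probability.

For $n=1$, \eqref{ind} follows from the two parts of Corollary \ref{const}, because $m(\pm\Lambda)$ is exponentially close to $\pm1$. To pass from $n$ to $n+1$, distinguish three cases.
\begin{itemize}
\item If $r(x_0)>a_n+3\Lambda$, use Corollary \ref{const}(a).
\item If $r(x_0)<a_n-3\Lambda$, use Corollary \ref{const}(b).
\item Otherwise put $e'=-\nabla r(x_0)$. On $B(x_0,2\Lambda)$ we have $-e'\cdot x\le r(x)\le-e'\cdot x+C\Lambda^2/w$. Apply Proposition \ref{front} with direction $e'$ and $s=-a_n+C\Lambda^2/w$. The losses $C\Lambda^2/w=C\e^2$ and $\e^{0.31}$ are both $o(\e T)$.
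\end{itemize}
This proves \eqref{ind}. Since $N\e T\gg w$ and $N\Lambda\ll R$, the case $n=N$ gives the first conclusion. The second follows from \eqref{ind} and Corollary \ref{const}(b) on each time step.
\end{proof}

\section{Proof of Theorem \ref{T1}: stability of a phase}\label{S6}

Choose $e$ with $H(e)=h_-$, so that the slab case of Lemma \ref{growth} applies. Tile space by the cells
\[
\{|z-iw|\le w/2,\ |y-jR|_\infty\le R/2\},\qquad (i,j)\in\Z\times\Z^{d-1}.
\]
We may assume that the point $x$ in \eqref{stay} is the origin. Call the site $\alpha=(i,j,n)$ \emph{bad} if $u(nT_*)<1-2\delta$ somewhere in the cell $(i,j)$. No site in layer $n=0$ is bad.

For $n\ge1$, consider the two events of Lemma \ref{growth} for the time interval $[(n-1)T_*,nT_*]$, centered at the cells $(i\pm1,j)$. Call $\alpha$ \emph{faulty} if one of them fails. Faults have a range of dependence that is bounded independently of $\e$. Hence there is $\bar p$, smaller than any power of $\e$, with
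\begin{equation}\label{faults}
\Pro(\text{all sites in }\Sigma\text{ are faulty})\le\bar p^{\,|\Sigma|}\qquad\text{for every finite }\Sigma .
\end{equation}
By Lemma \ref{growth}, a bad site $\alpha=(i,j,n)$ that is not faulty has two bad \emph{parents}
\[
\alpha^\pm=(i\pm1,j^\pm,n-1),\qquad|j^\pm-j|_\infty\le1 .
\]

The next lemma is Toom's contour argument \cite{Toom}, in the cycle form of \cite{SST}. We include the proof because we need the contour itself.

\begin{lemma}\label{contour}
Let $o$ be a bad site. For some $k\ge0$ there is a closed walk from $o$ with $3k$ steps that visits at least $k+1$ distinct faulty sites. The walk consists of $o$ and its ancestors, and each step changes each coordinate by at most $2$.
\end{lemma}

\begin{proof}
We use three kinds of steps:
\[
\mathsf D:\alpha\to\alpha^-,\qquad\mathsf J:\alpha^-\to\alpha^+,\qquad\mathsf U:\alpha^+\to\alpha .
\]
Consider closed walks from $o$ in which $\mathsf U$ is never immediately followed by $\mathsf D$. A \emph{tip} is a position of the walk that is neither entered by $\mathsf U$ nor left by $\mathsf D$.

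Suppose such a walk has $k$ steps $\mathsf J$. Replace each $\mathsf J$ by $\mathsf{UD}$ in its word. The tips become the local minima of the word, and the steps $\mathsf J$ become its interior local maxima. So there are $k+1$ tips. The coordinate $i$ changes by $+2$ along $\mathsf J$ and by $-1$ along $\mathsf D$ and $\mathsf U$. Since the walk is closed, it has $3k$ steps.

Two operations preserve this class of walks.
\begin{itemize}
\item At a tip $\alpha$ that is not faulty, insert the loop $\mathsf{DJU}$. This replaces the tip $\alpha$ by the tips $\alpha^-$ and $\alpha^+$.
\item If two tips are at the same site, delete the part of the walk between them. The merged position is again a tip.
\end{itemize}
Start from the trivial walk at $o$. Apply the first operation to every tip that is not faulty, then the second as long as possible, and repeat. The tips that are not faulty descend by one layer in each round. Since layer $0$ has no bad site, the procedure ends. At that point the tips are distinct and faulty.
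\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) By Lemma \ref{contour} and \eqref{faults},
\begin{equation}\label{peierls}
\Pro(o\text{ is bad})\le\sum_{k\ge0}C^k\bar p^{\,k+1}\le2\bar p .
\end{equation}
Let $t\in[nT_*,(n+1)T_*]$. If $u(t,0)<1-3\delta$, then either one of the sites $(0,j,n)$ with $|j|_\infty\le1$ is bad, or the event of Lemma \ref{growth} centered at the origin fails on this time interval. This proves \eqref{stay}.

(b) Let $\mu_+$ be a limit point of the time averages of the law of this solution. It exists by tightness, it is translation invariant, and it is invariant by the Feller property. The bound follows from (a) and Corollary \ref{const}(a).

(c) Lemma \ref{contour} applies to the periodic solution on $\R^d$. Let $\ell=\lfloor L/(CR)\rfloor$ with $C$ large. The faults along a walk of at most $\ell$ steps then have the same joint law as before, so \eqref{faults} holds for them. Contours with $3k\le\ell$ contribute at most $2\bar p$, as in \eqref{peierls}.

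A longer contour can be cut into at most $6k/\ell$ pieces of at most $\ell$ steps. One of the pieces visits at least $\ell/6$ distinct faulty sites. It starts in the backward cone of $o$, which has at most $C(1+t)^{d+1}$ sites. So long contours contribute at most
\[
C(1+t)^{d+1}\big(C\bar p^{\,1/6}\big)^\ell .
\]
Since $\ell\ge c\e^7L$, this is at most $\bar p$ when $L\ge\e^{-8}$ and $t\le\exp(\e^8L)$. We conclude as in (a).
\end{proof}

\section{Proof of Theorem \ref{T2}: loss of stability and uniqueness}\label{S7}

Now the ball case of Lemma \ref{growth} applies. We take the noise to be defined for all real times. Sites are pairs $(x,n)$ with $x\in\sigma\Z^d$, $\sigma=w/(2\sqrt d)$, and $n\in\Z$. The cube of side $\sigma$ centered at $x$ lies in $B(x,w/4)$; we call it the cell of $x$. Layer $n$ is the time interval $[nT_*,(n+1)T_*]$.

A site $(x,n)$ is \emph{open} if the event of Lemma \ref{growth}, centered at $x$, holds in layer $n$. Closed sites satisfy \eqref{faults}, and different layers are independent.

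\subsection{Nucleation}

\begin{lemma}\label{nucl}
For each small $\e$ there is $p_0>0$ with the following property. For each site $(x,n)$ there is an event of probability at least $p_0$, determined by the noise in a bounded part of layer $n$, on which every solution satisfies $u((n+1)T_*)\ge1$ on $B(x,w)$.
\end{lemma}

\begin{proof}
The functions $q*\phi$, $\phi\in C_c^\infty$, are dense in the continuous functions on a closed ball. Indeed, the Fourier transform of a measure on the ball that annihilates them has zero product with a nonzero entire function, and so vanishes. Given a large constant $K_1$, choose $\phi$ with $K_1\le\sqrt\e\,q*\phi\le K_1+1$ on $B(x,2w)$.

Consider the last two time units of the layer. Let $W'$ be $W$ with the drift $q*\phi$ subtracted during the last unit. Cover $B(x,w)$ by unit balls, and for each of them define $\zeta$ from $W'$, starting two units before the end of the layer. By Lemma \ref{conv} and the Cameron--Martin theorem, with positive probability all these $\zeta$ satisfy $\|\zeta\|_{C^1}\le\e^{0.495}$.

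On this event Lemma \ref{local}(a) gives $U\ge-C$ after the first unit. During the second unit, $U$ is a supersolution of \eqref{pde} with $K_1$ added to the right side. If $K_1$ is large, the function that increases linearly in time from $-C$ to $\Gamma(2)$ is a subsolution. Apply Lemma \ref{local}(b).
\end{proof}

Given a site $(x,n)$, explore its backward cluster in one coordinate direction $e_1$. That is, put $\Xi_0=\{x\}$ and
\[
\Xi_{k+1}=\{x'\pm\sigma e_1:\ x'\in\Xi_k,\ (x',n-k)\text{ is open}\}.
\]
Let $D=\inf\{k:\Xi_k=\emptyset\}$, and call the site \emph{rooted} if $D=\infty$. We use the contour estimate for oriented percolation in the plane \cite{Dur84,Dur95}. It states that, under \eqref{faults} and for small $\bar p$,
\begin{equation}\label{perc}
\Pro(j\le D<\infty)\le\tilde p^{\,j}\quad\text{for }j\ge1,\qquad\text{where }\tilde p=C\bar p^{\,c}.
\end{equation}
So $\tilde p$ is also smaller than any power of $\e$.

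\begin{proof}[Proof of Theorem \ref{T2}(a)]
Suppose that the event of Lemma \ref{nucl} occurs at $(x',n-k)$ for some $k\ge1$ and $x'\in\Xi_k$. Follow the open path from there up to $(x,n)$, using Lemma \ref{growth} at each site. If $(x,n)$ is open, every solution started by time $(n-k)T_*$ then satisfies $u\ge1-3\delta$ on the cell of $x$ throughout layer $n$.

The set $\Xi_k$ is independent of layer $n-k$. So, for any $k_0\ge1$, the probability that $D=\infty$ and no such nucleation occurs with $k\le k_0$ is at most $(1-p_0)^{k_0}$. Thus \eqref{stay} holds, with right side $\tilde p+(1-p_0)^{k_0}$, for solutions started $k_0+1$ layers earlier. Choose $k_0$ large. Only a bounded space-time region is involved, so the same bound holds on large tori.
\end{proof}

The proof also shows the following.
\begin{itemize}
\item[($*$)] Almost surely, if $(x,n)$ is rooted, then every solution started early enough satisfies $u\ge1-3\delta$ on the cell of $x$ throughout layer $n$.
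\end{itemize}

\subsection{Contraction}

We first show that for $k$ given sites in distinct layers,
\begin{equation}\label{chain}
\Pro(\text{none of them is rooted})\le2(2\tilde p)^k .
\end{equation}
Explore the cluster of the latest site. If it dies at depth $D_1$, it has used $D_1$ layers. Continue with the latest given site below these layers, and so on. The explorations are independent, and their depths add up to at least $k$. There are at most $2^j$ sequences of depths with sum $j$. So \eqref{perc} gives \eqref{chain}.

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Let $t=nT_*$. Let $u^1,u^2$ start at time $-t-t'$, with $t'\ge1$. Their difference $\omega$ solves
\[
d\omega=(\Delta\omega+\kappa\omega)\,dt+\sqrt\e\,\tilde\kappa\,\omega\,dW ,
\]
where $\kappa$ and $\tilde\kappa$ are difference quotients of $f$ and $g$. We have $\kappa\le C$ and $|\tilde\kappa|\le C$. Moreover, for some $\lambda_0>0$ independent of $\e$, we have $\kappa\le-\lambda_0$ wherever both solutions are at least $1-3\delta$.

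Let $\beta$ be an independent Brownian motion with generator $\Delta$, started at $0$. The Feynman--Kac formula for linear equations with spatially smooth noise (compare \cite{BC}) gives
\[
\omega(0,0)=\E_\beta\Big[\omega(-t,\beta_t)\,\exp\Big(\int_0^t\kappa(-s,\beta_s)\,ds\Big)\,\mathcal M\Big].
\]
Here $\mathcal M$ is the stochastic exponential of $\sqrt\e\int_{-t}^0\tilde\kappa(s,\beta_{-s})\,W(ds,\beta_{-s})$. For each path $\beta$ we have $\E\mathcal M^4\le e^{C\e t}$. By the Cauchy--Schwarz inequality, $\omega(0,0)^2\le I_1I_2$, where
\[
I_1=\E_\beta\exp\Big(2\int_0^t\kappa(-s,\beta_s)\,ds\Big),\qquad I_2=\E_\beta\big[\omega(-t,\beta_t)^2\mathcal M^2\big].
\]
The uniform moment bounds of Section \ref{S3} give $\E I_2\le Ce^{C\e t}$. It therefore suffices to prove that, for some $c>0$ independent of $\e$,
\begin{equation}\label{I1}
\lim_{n\to\infty}\limsup_{t'\to\infty}\Pro\big(I_1>2e^{-ct}\big)=0 .
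\end{equation}

For $0\le k<n$ let $\rho_k=T_*^{-1}\max_{s\le T_*}|\beta_{kT_*+s}-\beta_{kT_*}|$. Then $\E_\beta\exp(cT_*\rho_k^2)\le C$. So, for a large constant $A_1$, the paths with $\sum_k\rho_k^2>A_1n$ contribute at most $e^{-t}$ to $I_1$.

Fix a small $\eta>0$ and consider the other paths. At most $\eta n$ of their steps have $\rho_k>(A_1/\eta)^{1/2}$. Tile space by cubes of side $T_*$. The sequence of cubes that contain the points $\beta_{kT_*}$ takes at most $C^n$ values.

Fix such a sequence. Call step $k$ \emph{spoiled} if layer $-k-1$ has an unrooted site within distance $((A_1/\eta)^{1/2}+1)T_*$ of the $k$th cube. The number of sites in question is at most $\e^{-C}$ for each $k$. By \eqref{chain}, the probability that some sequence has at least $\eta n$ spoiled steps is at most
\[
2\,C^n\,2^n\,(2\e^{-C}\tilde p)^{\eta n}.
\]
This tends to zero as $n\to\infty$, provided $\e$ is small.

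Only finitely many sites are involved for each $n$. By ($*$), with probability tending to one as $t'\to\infty$, both solutions are at least $1-3\delta$ on the cells of all the rooted ones. Outside these two exceptional events, every path under consideration has $\kappa\le-\lambda_0$ during at least $(1-2\eta)n$ of its steps. For small $\eta$ this gives $\int_0^t\kappa\,ds\le-\lambda_0t/2$, which proves \eqref{I1}.

Hence $u^1(t,x)-u^2(t,x)\to0$ in probability, uniformly in the initial conditions. Take $u^2$ stationary with law $\mu_+$. Together with tightness, this shows that the law of every solution converges to $\mu_+$. In particular there is no other invariant measure.
\end{proof}

\section{Proof of Theorem \ref{T3}: dependence on the direction}\label{S8}

It suffices to find $\xi$ with
\begin{equation}\label{aniso}
\cK(\xi,0)\ne\cK(0,\xi^2).
\end{equation}
Indeed, let $e,e'$ be orthogonal unit vectors. By \eqref{H}, $H(e)-H(e')$ is an $L^2$-continuous quadratic form in $q$. Under \eqref{aniso} it is nonzero when $|\hat q|^2$ is concentrated near $\pm\xi e$. A nonzero continuous quadratic form is nonzero on an open dense set.

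We expand $\cK$ for large $\varrho^2=\xi^2+\nu$. For a bounded continuous function $\Psi(z,z')$, write $\Psi^\circ(z)=\Psi(z,z)$ and set
\[
\Upsilon(\Psi)=\int_0^\infty e^{-2\nu t}\big\la\vt',\big((e^{tA}\otimes e^{tA})\Psi\big)^\circ\big\ra\,dt .
\]
By \eqref{gap} and \eqref{ident}, $|\Upsilon(\Psi)|\le C\|\Psi\|$. If $\Psi$ is smooth with bounded derivatives, then
\[
\Upsilon\big((2\nu-A_z-A_{z'})\Psi\big)=\la\vt',\Psi^\circ\ra .
\]
Moreover $\cK(\xi,\nu)=-\frac14\Upsilon(e^{i\xi(z-z')}\gamma\otimes\gamma)$.

Conjugation by $e^{i\xi(z-z')}$ turns $2\nu-A_z-A_{z'}$ into $2\varrho^2-\mathcal B$, where
\[
\mathcal B=\Delta_2+\Sigma+2i\xi\partial,\qquad\Delta_2=\partial_z^2+\partial_{z'}^2,\quad\Sigma=\vt(z)+\vt(z'),\quad\partial=\partial_z-\partial_{z'} .
\]
Since $\|\mathcal B^j(\gamma\otimes\gamma)\|=O(\varrho^j)$, a finite Neumann series gives, for every $j_0$,
\begin{equation}\label{series}
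\cK(\xi,\nu)=-\frac14\sum_{j<j_0}(2\varrho^2)^{-j-1}\big\la\vt',(\mathcal B^j(\gamma\otimes\gamma))^\circ\big\ra+O(\varrho^{-j_0}).
\end{equation}

Expand $\mathcal B^j$ into words in the letters $\Delta_2$, $\Sigma$ and $2i\xi\partial$. Words with an odd number of letters $\partial$ produce antisymmetric functions, which vanish on the diagonal. Words without $\partial$ cancel in the difference $\cK(\xi,0)-\cK(0,\xi^2)$, since $\varrho=|\xi|$ in both terms. A word of length $j$ with $2l$ letters $\partial$ contributes $O(\xi^{2l-2j-2})$.

(i) The leading word is $(2i\xi\partial)^2$, and $(\partial^2(\gamma\otimes\gamma))^\circ=2(\gamma\gamma''-\gamma'^2)$. Hence
\[
\cK(\xi,0)-\cK(0,\xi^2)=\tfrac14\,\xi^{-4}\la\vt',\gamma\gamma''-\gamma'^2\ra+O(\xi^{-6}).
\]

(ii) We may take $\gamma=1$. A word contributes only if the first letter applied is $\Sigma$. If it has no other letter $\Sigma$, it produces on the diagonal a multiple of an even derivative of $\vt$, which is orthogonal to $\vt'$. So the leading words have two letters $\Sigma$ and two letters $\partial$. Applied to $1$, they give
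\[
\big(\Sigma\,\partial^2\Sigma+\partial(\Sigma\,\partial\Sigma)+\partial^2(\Sigma^2)\big)^\circ=(4+4+8)\,\vt\vt'' .
\]
Since $\la\vt',\vt\vt''\ra=-\frac12\int(\vt')^3dz$, \eqref{series} yields
\[
\cK(\xi,0)-\cK(0,\xi^2)=-\tfrac14\,\xi^{-8}\int(\vt')^3dz+O(\xi^{-10}).
\]

In both cases \eqref{aniso} holds for large $\xi$. \qed

\appendix
\section{Proofs of Lemmas \ref{local} and \ref{conv}}

\begin{proof}[Proof of Lemma \ref{local}]
(a) Let $\theta(x)=\rho/(\rho^2-|x-x_0|^2)$, so that $\Delta\theta\le C\theta^3$. Consider
\[
\Psi=C_*\big(1+\sup|\zeta|+(t-t_0)^{-1/2}+\theta\big).
\]
This function is infinite on the parabolic boundary and satisfies $\partial_t\Psi-\Delta\Psi\ge-CC_*^{-2}\Psi^3$.

Suppose that $U$ touches $\Psi$ from below for a first time. If $C_*$ is large, then $p(U+\zeta)=0$ at that point, and \eqref{pde} gives $\partial_t\Psi-\Delta\Psi\le-c\Psi^3$. This is impossible for large $C_*$. The same argument applies to $-U$.

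The lower bound uses only that $U$ is a supersolution. If $U(t_0)\ge-C_1$, it holds with $(t-t_0)^{-1/2}$ replaced by $C_1$.

(b) By the last remark, $U\ge-C_2$ on $[t_0,T]\times\overline{B(x_0,\Lambda)}$. Let
\[
\Psi=(C_1+C_2+1)\exp\Big(K_2(t-t_0)+\sqrt{1+|x-x_0|^2}-\Lambda\Big).
\]
Then $\underline U-U<\Psi$ on the parabolic boundary of this cylinder.

At a first point of equality, $\Psi\le C_1+C_2$ and $\nabla U=\nabla\underline U-\nabla\Psi$. So $U$ and $\nabla U$ are bounded there, and the nonlinear terms of \eqref{pde} for $U$ and for $\underline U$ differ by at most $C\Psi$. Hence $K_2\Psi\le\Delta\Psi+C\Psi\le C'\Psi$, which is impossible for large $K_2$. Thus $\underline U-U<\Psi$ throughout. Since $T\ll\Lambda$, we have $\Psi\le e^{-\Lambda/2}$ on $B(x_0,1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{conv}]
At a fixed point, each quantity is a stochastic integral. We bound the rate of its quadratic variation as a function of the lag $\sigma=t-s$.

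In (a) the rate is at most $C\theta^2e^{-2\sigma}$ for $Y$, and $C\theta^2\sigma^{-1}e^{-2\sigma}$ for $\nabla Y$.

In (b), because $Q$ has compact support, a kernel $P(y)$ gives a rate of at most
\[
C\theta^2\,\|P\|_{L^1}\min\big(\|P\|_{L^1},\|P\|_{L^\infty}\big).
\]
Since $d-1\ge1$, this is at most $C\theta^2(1+\sigma)^{-1/2}$ for $I$, and $C\theta^2\sigma^{-1}(1+\sigma)^{-1/2}$ for $\nabla I$.

For the gradients and $\sigma\le\e^2$, we instead move the derivative onto $G$ and $Q$, which gives a bounded rate. The quadratic variations are therefore at most $C\theta^2\log(1/\e)$ for $Y$, $\nabla Y$ and $\nabla I$, and at most $C\theta^2\sqrt T$ for $I$. The Burkholder--Davis--Gundy inequality gives the corresponding bounds for all moments.

The same computation for increments gives H\"older estimates in $(t,x)$, with a fixed positive exponent and with constants polynomial in $1/\e$. By Kolmogorov's criterion and a union bound over a net of polynomial size, the pointwise bounds extend, in the sense of $\prec$, to the supremum over $t\le T$ and over distances at most $8\Lambda$ from $x_0$. Farther away, the heat kernel supplies a Gaussian factor that is summable in the distance and smaller than any power of $\e$.
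\end{proof}

\end{document}
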